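\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Hp}{\mathbb H}
\newcommand{\ee}{\mathbf e}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\loc}{\operatorname{loc}}

\title[Boundary values of homeomorphisms with $p$-integrable distortion]
{Boundary values of planar homeomorphisms with $p$-integrable distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a sense-preserving homeomorphism of the unit circle $\T$, and let $p\in[1,\infty)$. We prove that $\varphi$ extends to a homeomorphism of the disk with distortion in $L_p$ if and only if $\log|\varphi(\xi)-\varphi(\zeta)|\in L_p(\T\times\T)$. The case $p=1$ is a theorem of Astala, Iwaniec, Martin and Onninen. More generally, for every convex doubling function $\Psi$ we determine the least value of $\int\Psi(K)$ up to a multiplicative constant, and we construct one extension which is optimal in this sense for all such $\Psi$ at once. The extension is built from layers whose depths are chosen according to the boundary datum, an idea taken from the limiting case of the trace theorem for Besov spaces. As an application, we treat mappings onto arbitrary Jordan domains.
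\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mappings of finite distortion generalize quasiconformal mappings by replacing the bound on the distortion with an integrability condition. They arise in degenerate elliptic equations, nonlinear elasticity and complex dynamics; see \cite{AIM,HKbook}. For each such class, a basic question is which boundary values its members can take. We answer this question for self-homeomorphisms of the disk with distortion in $L_p$.

We begin with the definitions. A homeomorphism $F$ between planar domains has \emph{finite distortion} if $F\in W^{1,1}_{\loc}$, its Jacobian $J_F$ is nonnegative, and $DF=0$ almost everywhere on $\{J_F=0\}$. Its \emph{distortion} is
\[
K_F:=\frac{|DF|^2}{J_F}\quad\text{on }\{J_F>0\},\qquad K_F:=1\quad\text{elsewhere},
\]
where $|\cdot|$ is the operator norm. Let $\D$ be the unit disk and let $\T=\partial\D$. Given a sense-preserving homeomorphism $\varphi:\T\to\T$, we write $\mathcal E(\varphi)$ for the set of homeomorphisms $F:\overline\D\to\overline\D$ which have finite distortion in $\D$ and equal $\varphi$ on $\T$. Those which also satisfy $F(0)=0$ form the set $\mathcal E_0(\varphi)$.

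\begin{problem}\label{Pr}
Let $p\in[1,\infty)$.
\begin{enumerate}
\item For which $\varphi$ is there $F\in\mathcal E(\varphi)$ with $K_F\in L_p(\D)$?
\item Express the infimum of $\int_\D K_F^p$ over $\mathcal E_0(\varphi)$ in terms of $\varphi$, up to a multiplicative constant.
\item Construct an extension which attains this infimum up to a multiplicative constant.
\end{enumerate}
\end{problem}

Let $h:\R\to\R$ be a lift of $\varphi$, so that $\varphi(e^{2\pi ix})=e^{2\pi ih(x)}$. The \emph{symmetric distortion} of $h$ is
\[
\rho_h(x,t):=\max\left\{\frac{h(x+t)-h(x)}{h(x)-h(x-t)},\ \frac{h(x)-h(x-t)}{h(x+t)-h(x)}\right\},\qquad x\in\R,\ t>0.
\]

\noindent\textbf{Previously known results.}
\begin{enumerate}
\item Beurling and Ahlfors \cite{BA} settled the case $p=\infty$. A quasiconformal extension exists exactly when $\rho_h$ is bounded, and it can be obtained by averaging $h$.

\item Astala, Iwaniec, Martin and Onninen \cite{AIMO} settled the case $p=1$; see also \cite{HKO}. Their criterion is
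\[
\iint_{\T\times\T}\bigl|\log|\varphi(\xi)-\varphi(\zeta)|\bigr|\,|d\xi|\,|d\zeta|<\infty .
\]
The proof uses the fact that $\int K_F$ is essentially the Dirichlet energy of $F^{-1}$, so that one may invert the harmonic extension of $\varphi^{-1}$. For $p>1$ the corresponding energy has the Jacobian in the denominator, and this argument is not available.

\item The minimization of $\int K_F^p$ for $p>1$ was studied by Iwaniec, Martin and Onninen \cite{IMO} and by Martin and Yao \cite{MY}. This theory starts from the assumption that one competitor of finite energy exists. Problem~\ref{Pr}(1) asks when that assumption holds.

\item Sufficient conditions for extensions with unbounded distortion were derived from the Beurling--Ahlfors formula in \cite{CCH,Zak}. Karafyllia and Ntalampekos \cite{KN} found the exact scope of this method: the Beurling--Ahlfors extension has $p$-integrable distortion if and only if $\rho_h$ is $p$-integrable.

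\item Koski and Onninen \cite{KO} showed that the Beurling--Ahlfors extension can miss the best integrability. They also characterized the circle homeomorphisms with an extension $F$ such that both $F$ and $F^{-1}$ have finite Sobolev energy.

\item Higher powers of $\log|\varphi(\xi)-\varphi(\zeta)|$ appear in the work of Koskela, Wang and Xu \cite{KWX}, where they characterize logarithmically weighted Dirichlet energies of the harmonic extension of $\varphi^{-1}$. Such energy bounds do not control the Jacobian from below.
\end{enumerate}

To the best of our knowledge, no necessary and sufficient condition in Problem~\ref{Pr} was known for any $p\in(1,\infty)$. We solve all three parts of the problem for every such $p$.

\subsection{Main results}
For $q\in[1,\infty)$, let $\mathfrak G_q$ be the class of functions $\Psi(t)=t\psi(t)$, $t\ge0$, where $\psi$ is nondecreasing, $\psi=1$ on $[0,1]$, and
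\begin{equation}\label{gauge}
\psi(\lambda t)\le\lambda^{q-1}\psi(t),\qquad \lambda\ge1,\ t\ge0 .
\end{equation}
Only the values of $\Psi$ on $[1,\infty)$ enter the theorems. On that half-line, $t^p$ agrees with a member of $\mathfrak G_p$. More generally, every convex doubling function with $\Psi(0)=0$ and $\Psi(1)=1$ agrees there with a member of some $\mathfrak G_q$. Put
\begin{equation}
\mathcal I_\Psi(\varphi):=\iint_{\T\times\T}\Psi\left(\log\frac{2e}{|\varphi(\xi)-\varphi(\zeta)|}\right)|d\xi|\,|d\zeta| .
\end{equation}

\begin{theorem}[Direct theorem]\label{Th.direct}
Let $q\in[1,\infty)$ and $\Psi\in\mathfrak G_q$. Then every $F\in\mathcal E_0(\varphi)$ satisfies
\[
\mathcal I_\Psi(\varphi)\le C(q)\int_\D\Psi(K_F)\,dz .
\]
\end{theorem}

The main contribution of the paper is the converse.

\begin{theorem}[Extension theorem]\label{Th.inverse}
For every sense-preserving homeomorphism $\varphi:\T\to\T$ there is a mapping $\Ext\varphi\in\mathcal E_0(\varphi)$, locally bi-Lipschitz in $\D\setminus\{0\}$, such that
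\[
\int_\D\Psi(K_{\Ext\varphi})\,dz\le C(q)\,\mathcal I_\Psi(\varphi)
\]
for all $q\in[1,\infty)$ and all $\Psi\in\mathfrak G_q$.
\end{theorem}

Together, the two theorems solve Problem~\ref{Pr}.

\begin{corollary}\label{Cor}
Let $p\in[1,\infty)$. The following conditions are equivalent:
\begin{enumerate}
\item there is $F\in\mathcal E(\varphi)$ with $K_F\in L_p(\D)$;
\item $\displaystyle\iint_{\T\times\T}\bigl|\log|\varphi(\xi)-\varphi(\zeta)|\bigr|^p\,|d\xi|\,|d\zeta|<\infty$;
\item $\displaystyle\int_0^1\!\!\int_0^1\bigl(\log\rho_h(x,t)\bigr)^p\,dx\,dt<\infty$.
\end{enumerate}
Moreover, for $\Psi\in\mathfrak G_q$ the three quantities
\[
\inf_{F\in\mathcal E_0(\varphi)}\int_\D\Psi(K_F)\,dz,\qquad \int_\D\Psi(K_{\Ext\varphi})\,dz,\qquad \mathcal I_\Psi(\varphi)
\]
are comparable, with constants depending only on $q$.
\end{corollary}

Thus the Beurling--Ahlfors extension needs $\rho_h\in L_p$, whereas the exact condition is $\log\rho_h\in L_p$.

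Our construction follows the idea behind the limiting trace theorem of Chikalov \cite{Ch}, which goes back to Gagliardo \cite{Gag} and to Burenkov and Gol'dman \cite{BG}. There the boundary datum is approximated with geometrically decreasing errors, and each approximant is placed in a layer whose depth is selected \emph{after} the datum is known. An averaging formula, by contrast, fixes in advance which approximant sits at which depth.

Here we approximate $h$ with error $e^\sigma$ by an increasing function. We place this approximant on a curve $y=\tau(x,\sigma)$ selected according to $h$, and map the curve to the horizontal line at height $e^\sigma$. Two features have no counterpart in \cite{Ch}. First, the extension must be injective, so the curves must foliate the half-plane. Second, the distortion penalizes thin layers as well as thick ones, so both the spacing of the curves and the derivatives of the approximants need two-sided bounds. No theorem of \cite{Ch} is used in the proofs.

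The result carries over to an arbitrary Jordan target $\Omega\subset\mathbb C$. Fix $w_0\in\Omega$ and a sense-preserving homeomorphism $\varphi:\T\to\partial\Omega$. The points $\varphi(\xi)$ and $\varphi(\zeta)$ divide $\partial\Omega$ into two arcs. Let $\omega_\varphi(\xi,\zeta)$ be the smaller of their harmonic measures at $w_0$.

\begin{theorem}\label{Th.jordan}
Let $\Psi\in\mathfrak G_q$. Then, with constants depending only on $q$,
\[
\inf_F\int_\D\Psi(K_F)\,dz\approx\iint_{\T\times\T}\Psi\left(\log\frac{e}{\omega_\varphi(\xi,\zeta)}\right)|d\xi|\,|d\zeta| ,
\]
where $F$ runs over the homeomorphisms $\overline\D\to\overline\Omega$ of finite distortion in $\D$ with $F|_\T=\varphi$ and $F(0)=w_0$.
\end{theorem}

The doubling condition \eqref{gauge} cannot simply be dropped; see Remark~\ref{Rm.exp}. In particular, we do not characterize the boundary values of mappings with exponentially integrable distortion.

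\subsection{Organization of the paper}
\begin{itemize}
\item Section 2 contains the notation and some auxiliary facts.
\item Section 3 proves the direct theorem.
\item Section 4 constructs the extension and estimates its distortion.
\item Section 5 proves Corollary~\ref{Cor} and Theorem~\ref{Th.jordan}, and gives examples.
\end{itemize}

\section{Preliminaries}

Unless stated otherwise, the constants implied by $\lesssim$ and $\approx$ depend at most on $q$. The symbol $|E|$ denotes the length, area or product measure of $E$, as appropriate. We identify $\R^2$ with $\mathbb C$ and put
\[
\Hp:=\R\times(0,\infty),\qquad \ee(z):=e^{2\pi iz},\qquad \Lambda(t):=1+\log^+\frac1t\quad(t>0).
\]
The map $\ee:\Hp\to\D\setminus\{0\}$ is a conformal covering. The function $\Lambda$ is nonincreasing.

\subsection{Gauge functions}
Let $\Psi\in\mathfrak G_q$. By \eqref{gauge}, $\psi$ is continuous and
\[
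\Psi(\lambda t)\le\lambda^q\Psi(t)\quad(\lambda\ge1),\qquad \Psi(s+t)\le2^q\bigl(\Psi(s)+\Psi(t)\bigr).
\]
We use these inequalities without further mention.

\begin{lemma}\label{Lm.gauge}
For $s,t\ge0$ and $\varepsilon\in(0,1]$,
\begin{equation}\label{young}
t\psi(s)\le\varepsilon\Psi(s)+\varepsilon^{1-q}\Psi(t).
\end{equation}
For $d>0$,
\begin{equation}\label{cake}
\Psi(\Lambda(d))\lesssim1+\int_0^{1/4}\mathbf 1_{\{2d<r\}}\,\psi(\Lambda(r))\,\frac{dr}r .
\end{equation}
\end{lemma}

\begin{proof}
If $t\le\varepsilon s$, then $t\psi(s)\le\varepsilon\Psi(s)$. Otherwise $t\psi(s)\le t\psi(t/\varepsilon)\le\varepsilon^{1-q}\Psi(t)$. This proves \eqref{young}.

Put $a=\Lambda(d)$. If $a\le10$, then \eqref{cake} is clear. If $a>10$, the integral in \eqref{cake} equals
\[
\int_{1+\log4}^{a-\log2}\psi(s)\,ds\ge\int_{a/2}^{3a/4}\psi(s)\,ds\ge\frac a4\,\psi\Bigl(\frac a2\Bigr)\gtrsim\Psi(a).\qedhere
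\]
\end{proof}

\subsection{Circle homeomorphisms and their extensions}
The lift $h$ is an increasing homeomorphism of $\R$ with $h(x+1)=h(x)+1$. Hence
\begin{equation}\label{floor}
\lfloor b-a\rfloor\le h(b)-h(a)\le\lceil b-a\rceil,\qquad a\le b .
\end{equation}
Define
\begin{equation}
W(x):=\int_{x-300}^{x+300}\Psi\bigl(\Lambda(|h(x')-h(x)|)\bigr)\,dx'\ \ge1 .
\end{equation}
The value $300$ has no significance beyond being large enough for Section 4.

\begin{lemma}\label{Lm.W}
One has $\int_0^1W(x)\,dx\lesssim\mathcal I_\Psi(\varphi)$.
\end{lemma}

\begin{proof}
Since $|\varphi(\ee(x'))-\varphi(\ee(x))|\le\min\{2,\,2\pi|h(x')-h(x)|\}$, we have
\[
\Lambda(|h(x')-h(x)|)\le3\log\frac{2e}{|\varphi(\ee(x'))-\varphi(\ee(x))|}.
\]
The right-hand side is $1$-periodic in $x'$. It remains to apply $\Psi$ and integrate.
\end{proof}

The following result is needed only for the direct theorem.

\begin{theorem}[\cite{HK,HKO}]\label{Th.HK}
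Let $U\subset\R^2$ be a domain, and let $F:U\to F(U)\subset\R^2$ be a homeomorphism of finite distortion with $K_F\in L_1(U)$. Then $F^{-1}\in W^{1,2}_{\loc}(F(U))$ and
\[
\int_{F(U)}|DF^{-1}|^2\,dw\le\int_UK_F\,dz .
\]
\end{theorem}

Let $F\in\mathcal E(\varphi)$ with $K_F\in L_1(\D)$, and let $g\ge0$ be continuous in $\D$. We apply Theorem~\ref{Th.HK} to the components of the open sets $\{g\circ F>t\}$ and integrate in $t$. This gives
\begin{equation}\label{change}
\int_\D|DF^{-1}(w)|^2g(w)\,dw\le\int_\D K_F(z)\,g(F(z))\,dz .
\end{equation}

\section{The direct theorem}

In this section the following objects are fixed:
\begin{enumerate}
\item a number $q\in[1,\infty)$ and a function $\Psi\in\mathfrak G_q$;
\item a mapping $F\in\mathcal E_0(\varphi)$ with $\int_\D\Psi(K_F)<\infty$, so that $K_F\in L_1(\D)$.
\end{enumerate}
Put
\[
G(u+iv):=F^{-1}(\ee(u+iv)),\qquad H(z):=\frac1{2\pi}\log\frac1{|F(z)|}.
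\]
The map $G$ is continuous on $\overline\Hp$ and $1$-periodic in $u$. It belongs to $W^{1,2}_{\loc}(\Hp)$ by Theorem~\ref{Th.HK}. For $r\in(0,1/4]$, let
\[
A(r):=\bigl|\{z\in\D:2H(z)<r\}\bigr|,\qquad
P(r):=\bigl|\{(\xi,\zeta)\in\T\times\T:2|\varphi(\xi)-\varphi(\zeta)|<r\}\bigr| .
\]

The next lemma is a length--area estimate. It leads to a weighted Dirichlet energy of the kind considered in \cite{KWX}.

\begin{lemma}\label{Lm.length}
For every $r\in(0,1/4]$,
\begin{equation}\label{AP}
A(r)+P(r)\lesssim\int_0^1\!\!\int_0^r|DG(u+iv)|^2\Bigl(\frac vr\Bigr)^{1/2}dv\,du .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\triangle_u$ be the closed triangle with vertices $u-r$, $u+r$ and $u+ir$, and let $\gamma_u$ be the union of its two slanted sides. Put
\[
\lambda(u):=\sqrt2\int_0^r\bigl(|DG(u-r+v+iv)|+|DG(u+r-v+iv)|\bigr)\,dv .
\]
The map $G$ is locally absolutely continuous on almost every line in each of the two slanted directions. Therefore $G(\gamma_u)$ has length at most $\lambda(u)$ for almost every $u$. By the Cauchy--Schwarz inequality with the weight $v^{1/2}$ and by periodicity,
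\begin{equation}\label{CS}
\frac1r\int_0^1\lambda(u)^2\,du\lesssim\int_0^1\!\!\int_0^r|DG(u+iv)|^2\Bigl(\frac vr\Bigr)^{1/2}dv\,du .
\end{equation}

\emph{Step 2.} Let $\zeta_u:=G(u-r)\in\T$. We claim that for almost every $u$ the set $G(\triangle_u)$ lies in the closed disk $\overline B(\zeta_u,2\lambda(u))$.

This is obvious if $\lambda(u)\ge1$, so let $\lambda(u)<1$. The boundary of $G(\triangle_u)$ relative to $\overline\D$ is $G(\gamma_u)$, which lies in $\overline B(\zeta_u,\lambda(u))$. The set $\overline\D\setminus\overline B(\zeta_u,\lambda(u))$ is connected, misses this boundary, and contains $0$. Since $F(0)=0$, we have $0\notin G(\triangle_u)$. Hence that set is disjoint from $G(\triangle_u)$, and the claim follows.

Consequently, $G(\triangle_u)$ has area $\lesssim\lambda(u)^2$, and $G(\triangle_u)\cap\T$ has length $\lesssim\lambda(u)$.

\emph{Step 3.} Suppose that $2H(z)<r$, and write $F(z)=\ee(u_0+iH(z))$. Then $z\in G(\triangle_u)$ whenever $|u-u_0|<r/2$.

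Similarly, suppose that $2|\varphi(\xi)-\varphi(\zeta)|<r$. We can write $\varphi(\xi)=\ee(u_0)$ and $\varphi(\zeta)=\ee(u_1)$ with $|u_0-u_1|<r/8$. Then $\xi,\zeta\in G(\triangle_u)\cap\T$ whenever $|u-u_0|<r/2$.

By Fubini's theorem and Step 2,
\[
r\bigl(A(r)+P(r)\bigr)\le\int_0^1\bigl(|G(\triangle_u)|+|G(\triangle_u)\cap\T|^2\bigr)\,du\lesssim\int_0^1\lambda(u)^2\,du .
\]
Now \eqref{AP} follows from \eqref{CS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th.direct}]
For $n\ge1$, the function $t\min\{\psi(t),n\}$ belongs to $\mathfrak G_q$. By monotone convergence, we may therefore assume that $\psi$ is bounded. Put
\[
X:=\int_\D\Psi(\Lambda(H(z)))\,dz .
\]
For $0<d\le2$ one has $\log(2e/d)\le2\Lambda(d)$. We apply \eqref{cake} with $d=H(z)$ and with $d=|\varphi(\xi)-\varphi(\zeta)|$, and integrate. This gives
\[
X+\mathcal I_\Psi(\varphi)\lesssim1+\int_0^{1/4}\psi(\Lambda(r))\bigl(A(r)+P(r)\bigr)\frac{dr}r .
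\]
For $r>v$ we have $\psi(\Lambda(r))\le\psi(\Lambda(v))$, and $\int_v^\infty(v/r)^{1/2}\,dr/r=2$. Thus Lemma~\ref{Lm.length}, the conformal invariance of the Dirichlet integral and \eqref{change} yield
\begin{equation}\label{preabsorb}
\begin{split}
X+\mathcal I_\Psi(\varphi)&\lesssim1+\int_0^1\!\!\int_0^\infty|DG(u+iv)|^2\,\psi(\Lambda(v))\,dv\,du\\
&\le1+\int_\D K_F(z)\,\psi(\Lambda(H(z)))\,dz .
\end{split}
\end{equation}
The right-hand side is finite because $\psi$ is bounded. Hence $X<\infty$. By \eqref{young}, the last integral in \eqref{preabsorb} is at most
\[
\varepsilon X+\varepsilon^{1-q}\int_\D\Psi(K_F)\,dz .
\]
For a small $\varepsilon=\varepsilon(q)$, the term $\varepsilon X$ is absorbed by the left-hand side. Since $\int_\D\Psi(K_F)\ge\pi$, the theorem follows.
\end{proof}

\section{The inverse theorem}

In this section the following objects are fixed:
\begin{enumerate}
\item a sense-preserving homeomorphism $\varphi$ of $\T$ and its lift $h$;
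\item the measure $\mu$ on $\R$ given by $\mu((a,b))=h(b)-h(a)$.
\end{enumerate}
The construction does not involve $\Psi$, which enters only in Lemma~\ref{Lm.line}.

We start with the depths of the layers. For $(x,y)\in\Hp$, put
\[
m(x,y):=h(x+y)-h(x-y),\qquad \chi(y):=\frac12+\frac1\pi\arctan(\log y)\in(0,1),
\]
and
\begin{equation}\label{Vdef}
V(x,y):=\frac1{\log2}\int_1^2\log m(x,ty)\,\frac{dt}t+\chi(y).
\end{equation}
The layers will be the level curves of $V$. Averaging $\log m$, rather than $m$, keeps the layers from becoming too thin. The term $\chi$ keeps them from becoming too thick.

The function $V$ is continuous, it is $1$-periodic in $x$, and
\begin{equation}\label{Vbounds}
m(x,y)\le e^{V(x,y)}\le e\,m(x,2y).
\end{equation}
It is continuously differentiable in $y$, with
\begin{equation}\label{Ndef}
N(x,y):=y\,\partial_yV(x,y)=\log_2\frac{m(x,2y)}{m(x,y)}+\frac1{\pi(1+\log^2y)}>0 .
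\end{equation}
Hence $V(x,\cdot)$ is an increasing bijection of $(0,\infty)$ onto $\R$. We denote its inverse by $\tau(x,\cdot)$.

\begin{lemma}\label{Lm.depth}
For all $x,x',\sigma\in\R$,
\begin{equation}\label{tau}
|\tau(x,\sigma)-\tau(x',\sigma)|\le|x-x'|,\qquad \partial_\sigma\tau(x,\sigma)=\frac{\tau(x,\sigma)}{N(x,\tau(x,\sigma))}.
\end{equation}
The map $T(x,\sigma):=(x,\tau(x,\sigma))$ is a locally bi-Lipschitz homeomorphism of $\R^2$ onto $\Hp$.
\end{lemma}

\begin{proof}
Let $d=|x-x'|$. For $t\ge1$,
\[
m(x',ty)\le m(x,ty+d)\le m(x,t(y+d)).
\]
Since $\chi$ is increasing, it follows that
\begin{equation}\label{cone}
V(x',y)\le V(x,y+d).
\end{equation}
Taking $y=\tau(x',\sigma)$, we get $\tau(x,\sigma)\le\tau(x',\sigma)+d$. By symmetry, the first formula in \eqref{tau} follows. The second is the rule for differentiating an inverse function.

As $N$ is continuous and positive, \eqref{tau} shows that $T$ is locally Lipschitz. Its inverse $(x,y)\mapsto(x,V(x,y))$ is locally Lipschitz by \eqref{Ndef} and \eqref{cone}.
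\end{proof}

Next we construct the approximants. For $x,\sigma\in\R$, let
\[
I(x,\sigma):=\{t\in\R:|h(t)-h(x)|<e^\sigma\},\qquad R(x,\sigma):=|I(x,\sigma)| .
\]
This is an open interval containing $x$, and each of its two parts on either side of $x$ has $\mu$-measure $e^\sigma$. Note that $t\in I(x,\sigma)$ if and only if $x\in I(t,\sigma)$. By \eqref{Vbounds}, the interval $I(x,\sigma)$ contains all $t$ with $|t-x|<\tau(x,\sigma)$. Together with \eqref{floor}, this gives
\begin{equation}\label{Rbounds}
2\tau(x,\sigma)\le R(x,\sigma)\le2e^\sigma+1 .
\end{equation}

\begin{lemma}\label{Lm.approx}
There is a Borel function $(x,\sigma)\mapsto h_\sigma(x)$ on $\R^2$ with the following properties for every $\sigma\in\R$.
\begin{enumerate}
\item One has $h_\sigma(x+1)=h_\sigma(x)+1$ and $|h_\sigma(x)-h(x)|\le e^\sigma$ for all $x$.
\item The function $h_\sigma$ is a primitive of a function $p_\sigma$, jointly Borel in $(x,\sigma)$, which satisfies
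\begin{equation}\label{pbounds}
\frac{e^{\sigma-1}}{5\tau\bigl(2+\log(2R(x,\sigma+1)/\tau)\bigr)^2}\le p_\sigma(x)\le\frac{4e^\sigma}{\tau},\qquad\text{where }\tau=\tau(x,\sigma).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We spread the $\mu$-mass at each point $t$ over the interval $I(t,\sigma)$.

\emph{Step 1: the kernel.} For $R>0$, put
\[
w_R(r):=\frac1{r\bigl(2+\log(2R/r)\bigr)^2},\qquad 0<r\le2R .
\]
This function is decreasing, and
\[
\frac1{8R}\le w_R(r)\le\frac1{4r},\qquad\int_0^{2R}w_R(r)\,dr=\frac12 .
\]
Let $r_\sigma(t,x):=|x-t|+\tau(t,\sigma)$. If $x\in I(t,\sigma)$, then $r_\sigma(t,x)<2R(t,\sigma)$ by \eqref{Rbounds}. Define
\[
Z(t,\sigma):=\int_{I(t,\sigma)}w_{R(t,\sigma)}(r_\sigma(t,x))\,dx,\qquad
k_\sigma(t,x):=\frac{w_{R(t,\sigma)}(r_\sigma(t,x))}{Z(t,\sigma)}\quad\text{for }x\in I(t,\sigma),
\]
and put $k_\sigma(t,x):=0$ for other $x$. Then $1/8\le Z\le1$, and $k_\sigma(t,\cdot)$ is a probability density.

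\emph{Step 2: the approximant.} Set
\[
p_\sigma(x):=\int_\R k_\sigma(t,x)\,d\mu(t),\qquad
h_\sigma(x):=h(x)+\int_\R\left(\int_{-\infty}^xk_\sigma(t,x')\,dx'-\mathbf 1_{\{t<x\}}\right)d\mu(t).
\]
The expression in parentheses vanishes unless $t\in I(x,\sigma)$. It lies in $[-1,0]$ for $t<x$ and in $[0,1]$ for $t\ge x$. Hence $|h_\sigma-h|\le e^\sigma$. By Fubini's theorem,
\[
h_\sigma(x_2)-h_\sigma(x_1)=\int_{x_1}^{x_2}p_\sigma(x)\,dx .
\]
The periodicity and measurability assertions are clear from the formulas.

\emph{Step 3: the bounds.} Fix $x$ and write $\tau=\tau(x,\sigma)$. By \eqref{tau}, $r_\sigma(t,x)\ge\tau$ for every $t$. Thus $k_\sigma(t,x)\le2/\tau$. Since $k_\sigma(\cdot,x)$ vanishes outside $I(x,\sigma)$, which has $\mu$-measure $2e^\sigma$, the upper bound in \eqref{pbounds} follows.

For the lower bound, let $E:=I(x,\sigma)\cap(x-2\tau,x+2\tau)$. If $E=(x-2\tau,x+2\tau)$, then $\mu(E)=m(x,2\tau)\ge e^{\sigma-1}$ by \eqref{Vbounds}. Otherwise $E$ contains one of the two parts of $I(x,\sigma)$, and $\mu(E)\ge e^\sigma$.

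For $t\in E$, \eqref{tau} gives $\tau\le r_\sigma(t,x)\le5\tau$. Also $I(t,\sigma)\subset I(x,\sigma+1)$, so $R(t,\sigma)\le R(x,\sigma+1)$. Therefore
\[
k_\sigma(t,x)\ge\frac1{5\tau\bigl(2+\log(2R(x,\sigma+1)/\tau)\bigr)^2},\qquad t\in E .
\]
Integration over $E$ completes the proof.
\end{proof}

We now define the extension to the half-plane:
\begin{equation}\label{Fdef}
U(x,\sigma):=\int_\sigma^{\sigma+1}h_s(x)\,ds,\qquad
\widetilde F(x,y):=\bigl(U(x,V(x,y)),\ e^{V(x,y)}\bigr).
\end{equation}
Its distortion will be estimated in terms of $N$ and the functions
\begin{equation}\label{Ldef}
\delta(x,y):=\min\{1,\ V(x,2y)-V(x,y)\},\qquad
L(x,y):=2+\log\frac{2R(x,V(x,y)+2)}{y}.
\end{equation}
Note that $0<\delta\le1$ and $L\ge2$.

\begin{lemma}\label{Lm.pointwise}
The map $\widetilde F$ is a sense-preserving, locally bi-Lipschitz homeomorphism of $\Hp$ onto itself, and it commutes with the translation $x\mapsto x+1$. As $y\to0$, it converges to $(h(x),0)$ uniformly in $x$. Almost everywhere in $\Hp$,
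\begin{equation}\label{Kpoint}
K_{\widetilde F}\lesssim\frac1N+\frac{NL^2}{\delta},
\end{equation}
with an absolute constant.
\end{lemma}

\begin{proof}
\emph{Step 1: derivatives of $U$.} By Lemma~\ref{Lm.approx}, the function $U$ is absolutely continuous in each variable, and almost everywhere
\begin{equation}\label{Usigma}
|\partial_\sigma U|=|h_{\sigma+1}-h_\sigma|\le4e^\sigma,\qquad \partial_xU=\int_0^1p_{\sigma+s}(x)\,ds .
\end{equation}
Write $y=\tau(x,\sigma)$. For $s\in[0,1]$ we have $\tau(x,\sigma+s)\ge y$ and $R(x,\sigma+s+1)\le R(x,\sigma+2)$. For $s\in[0,\delta(x,y)]$ we also have $\tau(x,\sigma+s)\le2y$. Hence \eqref{pbounds} gives
\begin{equation}\label{Ux}
\frac{\delta(x,y)}{10e\,L(x,y)^2}\le\frac{y\,\partial_xU(x,\sigma)}{e^\sigma}\le4e .
\end{equation}

\emph{Step 2: the homeomorphism.} Let $S(x,\sigma):=(U(x,\sigma),e^\sigma)$. By \eqref{Usigma} and \eqref{Ux}, $U$ is locally Lipschitz and $\partial_xU$ is locally bounded away from zero. Moreover, $U(x+1,\sigma)=U(x,\sigma)+1$, so each $U(\cdot,\sigma)$ is an increasing bijection of $\R$. Thus $S$ is a locally bi-Lipschitz homeomorphism of $\R^2$ onto $\Hp$.

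Since $\widetilde F=S\circ T^{-1}$, Lemma~\ref{Lm.depth} shows that $\widetilde F$ is a locally bi-Lipschitz homeomorphism of $\Hp$. It commutes with the unit translation because $V$ is periodic in $x$. By \eqref{Vbounds} and the uniform continuity of $h$, $e^{V(x,y)}\to0$ uniformly as $y\to0$. Finally, $|U(x,\sigma)-h(x)|\le e^{\sigma+1}$, which gives the boundary values.

\emph{Step 3: the distortion.} Almost everywhere,
\[
DS=\begin{pmatrix}1&e^{-\sigma}\partial_\sigma U\\0&1\end{pmatrix}\begin{pmatrix}\partial_xU&0\\0&e^\sigma\end{pmatrix},\qquad
DT=\begin{pmatrix}1&0\\\partial_x\tau&1\end{pmatrix}\begin{pmatrix}1&0\\0&\partial_\sigma\tau\end{pmatrix}.
\]
Locally bi-Lipschitz maps preserve null sets, so the chain rule applies almost everywhere. It gives
\[
D\widetilde F=\begin{pmatrix}1&e^{-\sigma}\partial_\sigma U\\0&1\end{pmatrix}
\begin{pmatrix}\partial_xU&0\\0&e^\sigma/\partial_\sigma\tau\end{pmatrix}
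\begin{pmatrix}1&0\\-\partial_x\tau&1\end{pmatrix}.
\]
In particular, the Jacobian is positive. The two outer factors have determinant one, and their entries are bounded by \eqref{Usigma} and \eqref{tau}. Therefore $K_{\widetilde F}\lesssim a+1/a$, where
\[
a:=\frac{\partial_xU\,\partial_\sigma\tau}{e^\sigma}=\frac1N\cdot\frac{y\,\partial_xU}{e^\sigma}.
\]
Now \eqref{Kpoint} follows from \eqref{Ux}.
\end{proof}

\begin{lemma}\label{Lm.far}
Almost everywhere in $\{y\ge1\}$, the distortion $K_{\widetilde F}$ is bounded by an absolute constant.
\end{lemma}

\begin{proof}
Let $y\ge1$. By \eqref{floor},
\[
y\le m(x,y)\le3y,\qquad m(x,2y)-m(x,y)\ge2\lfloor y\rfloor\ge y .
\]
So $4/3\le m(x,2y)/m(x,y)\le6$, and hence $N\approx1$ in $\{y\ge1\}$. It follows that $\delta\approx1$ there as well. By \eqref{Vbounds} and \eqref{Rbounds}, $R(x,V(x,y)+2)\lesssim y$, so $L\lesssim1$. It remains to apply \eqref{Kpoint}.
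\end{proof}

The next lemma is the main estimate. It is proved on each vertical line separately.

\begin{lemma}\label{Lm.line}
Let $\Psi\in\mathfrak G_q$. For every $x\in\R$,
\begin{equation}\label{line}
\int_0^1\Psi\left(\frac1N+\frac{NL^2}\delta\right)dy\lesssim W(x).
\end{equation}
\end{lemma}

\begin{proof}
We fix $x$ and regard all quantities as functions of $y\in(0,1]$. We write $\sigma=V(x,y)$. By \eqref{Ndef},
\begin{equation}\label{subst}
N\,dy=y\,d\sigma .
\end{equation}

\emph{Step 1: reduction.} Let $B(y):=\Lambda(m(x,y))$, a nonincreasing function of $y$. Since $m(x,2y)\le4$, the bounds \eqref{Vbounds} and \eqref{Rbounds} give
\begin{equation}\label{range}
1-B(y)\le\sigma<3,\qquad R(x,\sigma+2)<300 .
\end{equation}
From \eqref{Ndef}, \eqref{Ldef} and the inequality $V(x,2y)-V(x,y)\ge\chi(2y)-\chi(y)$, we obtain
\begin{equation}\label{crude}
N\lesssim B(y),\qquad\frac1N\lesssim\Lambda(y)^2,\qquad\frac1\delta\lesssim\Lambda(y)^2,\qquad L\lesssim\Lambda(y).
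\end{equation}
In particular,
\[
\int_0^1\Psi(1/N)\,dy\lesssim\int_0^1\Lambda(y)^{2q}\,dy\lesssim1\le W(x).
\]
Also, by \eqref{gauge} and \eqref{crude},
\[
\Psi\Bigl(\frac{NL^2}\delta\Bigr)\le N\Bigl(\frac{L^2}\delta\Bigr)^q\psi(N)\lesssim N\Bigl(\frac{L^2}\delta\Bigr)^q\psi(B).
\]
It therefore suffices to show that $\mathcal J(E_i)\lesssim W(x)$ for $i=1,2,3$, where
\[
\mathcal J(E):=\int_E\Bigl(\frac{L^2}\delta\Bigr)^q\psi(B)\,N\,dy
\]
and $(0,1]$ is split into the sets
\[
E_1:=\{\delta<1\},\qquad
E_2:=\bigl\{\delta=1,\ L^{4q}\Lambda(e^\sigma)\le B\bigr\},\qquad
E_3:=\bigl\{\delta=1,\ L^{4q}\Lambda(e^\sigma)>B\bigr\}.
\]

For $j\ge1$, put $\Delta_j:=(2^{-j},2^{1-j}]$ and $B_j:=B(2^{-j})$. Then $B\le B_j$ on $\Delta_j$ and $B\ge B_j$ on $\Delta_{j+1}$. Since $m(x,y)\ge h(x+y)-h(x)$,
\begin{equation}\label{Bsum}
\sum_{j\ge1}2^{-j}\Psi(B_j)\le2\int_0^{1/2}\Psi(B(y))\,dy\le2W(x).
\end{equation}

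\emph{Step 2: the set $E_1$.} Let $y<y'$ be two points of $E_1\cap\Delta_j$. Then $y'<2y$, and so
\[
V(x,y')-V(x,y)\le V(x,2y)-V(x,y)<1 .
\]
Hence the values of $\sigma$ on $E_1\cap\Delta_j$ lie in an interval of length one. By \eqref{subst},
\[
\int_{E_1\cap\Delta_j}N\,dy\le2^{1-j}.
\]
On $\Delta_j$ we have $L^2/\delta\lesssim j^4$ by \eqref{crude}. Using \eqref{young} with $\varepsilon=1$, and then \eqref{Bsum}, we get
\[
\mathcal J(E_1)\lesssim\sum_{j\ge1}2^{-j}j^{4q}\psi(B_j)\le\sum_{j\ge1}2^{-j}\bigl(\Psi(B_j)+\Psi(j^{4q})\bigr)\lesssim W(x).
\]

\emph{Step 3: the set $E_2$.} On $E_2\cap\Delta_j$ we have $L^{2q}\le B_j^{1/2}\Lambda(e^\sigma)^{-1/2}$, and $1-B_j\le\sigma<3$ by \eqref{range}. Moreover,
\[
\int_{1-B_j}^3\Lambda(e^\sigma)^{-1/2}\,d\sigma\le3+2B_j^{1/2}\le5B_j^{1/2}.
\]
By \eqref{subst} and \eqref{Bsum},
\[
\mathcal J(E_2)\le\sum_{j\ge1}2^{1-j}\psi(B_j)\cdot5B_j\lesssim W(x).
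\]

\emph{Step 4: the set $E_3$.} On $E_3$, condition \eqref{gauge} gives $\psi(B)\le L^{4q(q-1)}\psi(\Lambda(e^\sigma))$. Since $(2+\log2t)^{4q^2}\lesssim t$ for $t\ge1$, the definition of $L$ gives $yL^{4q^2}\lesssim R(x,\sigma+2)$. Thus, by \eqref{subst},
\[
\mathcal J(E_3)\lesssim\int_{-\infty}^3\psi(\Lambda(e^\sigma))\,R(x,\sigma+2)\,d\sigma
=\int_{-\infty}^3\int_{I(x,\sigma+2)}\psi(\Lambda(e^\sigma))\,dx'\,d\sigma .
\]
We change the order of integration. By \eqref{Rbounds}, only points with $|x'-x|<300$ contribute. For such a point $x'\ne x$, put $d=|h(x')-h(x)|$. Then $\sigma$ runs over the interval $(\log d-2,3)$. This interval has length at most $5\Lambda(d)$, and $\Lambda(e^\sigma)\le3\Lambda(d)$ on it. The integral in $\sigma$ is therefore $\lesssim\Psi(\Lambda(d))$. Hence $\mathcal J(E_3)\lesssim W(x)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th.inverse}]
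Extend $\widetilde F$ to $\overline\Hp$ by the boundary values $h$, and define $F=\Ext\varphi$ by
\[
F(\ee(z)):=\ee(\widetilde F(z))\quad(z\in\overline\Hp),\qquad F(0):=0 .
\]
By Lemma~\ref{Lm.pointwise}, $F$ is a well-defined bijection of $\overline\D$. It is continuous away from the origin, locally bi-Lipschitz in $\D\setminus\{0\}$, and equal to $\varphi$ on $\T$. It is also continuous at the origin, because $e^{V(x,y)}\ge m(x,y)\ge y$ for $y\ge1$. So $F$ is a homeomorphism of $\overline\D$.

As $\ee$ is conformal, $K_F\circ\ee=K_{\widetilde F}$. By Lemma~\ref{Lm.far}, $|DF|^2\lesssim J_F$ in a punctured neighborhood of the origin. Since $\int J_F\le\pi$, the differential is square integrable there. Moreover, $F$ is locally absolutely continuous on every line which misses the origin. Hence $F\in W^{1,2}_{\loc}(\D)$, and $F\in\mathcal E_0(\varphi)$.

Finally, Lemmas~\ref{Lm.pointwise}, \ref{Lm.far}, \ref{Lm.line} and \ref{Lm.W} give
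\[
\int_\D\Psi(K_F)\,dz=4\pi^2\int_0^1\!\!\int_0^\infty\Psi(K_{\widetilde F})\,e^{-4\pi y}\,dy\,dx
\lesssim1+\int_0^1W(x)\,dx\lesssim\mathcal I_\Psi(\varphi).\qedhere
\]
\end{proof}

\section{Symmetric distortion, Jordan domains and examples}

\subsection{The criterion in terms of symmetric distortion}

\begin{proposition}\label{Prop.rho}
For $p\in[1,\infty)$, conditions \textup{(2)} and \textup{(3)} of Corollary~\ref{Cor} are equivalent.
\end{proposition}

\begin{proof}
Put $\beta(x,t):=-\log(h(x+t)-h(x))$. This function is $1$-periodic in $x$. It is nonnegative for $t\le1$ and nonpositive for $t\ge1$. Let $\|\cdot\|$ denote the norm of $L_p((0,1)^2)$.

For $t\in(0,1)$ and $d=h(x+t)-h(x)$, we have
\[
|\varphi(\ee(x+t))-\varphi(\ee(x))|=2\sin\pi d\approx\min\{d,1-d\},\qquad -\log(1-d)=\beta(x+t,1-t).
\]
Hence condition (2) is equivalent to $\|\beta\|<\infty$.

For $t\le1$ we have $\log\rho_h(x,t)\le\beta(x,t)+\beta(x-t,t)$. So $\|\log\rho_h\|\le2\|\beta\|$.

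Conversely,
\[
h(x+2t)-h(x)\le2\rho_h(x+t,t)\bigl(h(x+t)-h(x)\bigr).
\]
We iterate this inequality until the length of the interval exceeds one, and obtain
\[
\beta(x,t)\le\sum_{j\ge0:\ 2^jt\le1}\log\bigl(2\rho_h(x+2^jt,2^jt)\bigr).
\]
By Minkowski's inequality and periodicity, $\|\beta\|\le\sum_{j\ge0}2^{-j/p}\|\log(2\rho_h)\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
The comparability of the three quantities is immediate from Theorems~\ref{Th.direct} and~\ref{Th.inverse}. Now let $\Psi(t)=\max\{t,t^p\}$. Then condition (2) means that $\mathcal I_\Psi(\varphi)<\infty$, so (2) implies (1).

Assume (1), and choose a conformal automorphism $M$ of $\D$ with $M(F(0))=0$. Then $M\circ F\in\mathcal E_0(M\circ\varphi)$ and $K_{M\circ F}=K_F$. By Theorem~\ref{Th.direct}, $\mathcal I_\Psi(M\circ\varphi)<\infty$. Since $M$ is bi-Lipschitz on $\T$, condition (2) follows. Proposition~\ref{Prop.rho} gives the remaining equivalence.
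\end{proof}

\subsection{Jordan domains}

\begin{proof}[Proof of Theorem~\ref{Th.jordan}]
Let $\Theta:\Omega\to\D$ be a conformal map with $\Theta(w_0)=0$. By Carath\'eodory's theorem, it extends to a homeomorphism of the closures. The correspondence $F\mapsto\Theta\circ F$ is a bijection from the class of competitors onto $\mathcal E_0(\Theta\circ\varphi)$, and it preserves the distortion. By the conformal invariance of harmonic measure,
\[
|\Theta(\varphi(\xi))-\Theta(\varphi(\zeta))|=2\sin\bigl(\pi\omega_\varphi(\xi,\zeta)\bigr)\approx\omega_\varphi(\xi,\zeta).
\]
It remains to apply Corollary~\ref{Cor} to $\Theta\circ\varphi$.
\end{proof}

\subsection{Examples}

\begin{example}
If $\varphi^{-1}$ is H\"older continuous, then condition (2) of Corollary~\ref{Cor} holds for every finite $p$. Thus $K_{\Ext\varphi}\in L_p(\D)$ for all $p<\infty$, whatever the modulus of continuity of $\varphi$ itself may be.

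For instance, let $h(x)=x$ on $[-1/4,0]$, let $h(x)=x^3$ on $[0,1/4]$, and let $h$ be affine on $[1/4,3/4]$. Then $h^{-1}$ is H\"older continuous. On the other hand, $\rho_h(x,t)\ge1/(8t^2)$ for $0<2x<t<1/8$, so $\rho_h$ is not integrable near the origin. By \cite{KN}, the distortion of the Beurling--Ahlfors extension of $h$ is not even integrable there.
\end{example}

\begin{example}
Let $\alpha>0$. Suppose that $h(x)=\operatorname{sgn}(x)\exp(-|x|^{-\alpha})$ near $0$, and that $h$ is smooth with positive derivative away from the integers. For $x,x'$ near $0$ and $r=\max\{|x|,|x'|\}$,
\[
r^{-\alpha}\lesssim\Lambda(|h(x)-h(x')|)\lesssim r^{-\alpha}+\Lambda(|x-x'|),
\]
with constants depending on $\alpha$. The first inequality follows from $|h(x)-h(x')|\le2\exp(-r^{-\alpha})$. The second follows by bounding $h'$ from below on $\{r/2\le|t|\le r\}$.

So an extension with distortion in $L_p$ exists if and only if $\alpha p<2$. In particular, different exponents $p$ give different classes of boundary values.
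\end{example}

\begin{remark}\label{Rm.exp}
The criterion is false for exponential gauges. Let
\[
g(r):=\tfrac14\exp(\log^24-\log^2r),\qquad 0<r\le\tfrac14 .
\]
On the half-disk $\{z\in\overline\Hp:|z|\le1/4\}$, put $\widetilde F(z)=g(|z|)z/|z|$, with $\widetilde F(0)=0$. Repeat this map periodically, and let $\widetilde F$ be the identity elsewhere. On the half-disk, $K_{\widetilde F}(z)=2\log(1/|z|)$. Hence the induced self-map $F$ of the disk satisfies $\exp(K_F/2)\in L_1(\D)$.

However, its boundary values satisfy $|h(x)-h(x')|\le2g(r)$ for $|x|,|x'|\le r$. For every $c>0$ we have $r^2g(r)^{-c}\to\infty$ as $r\to0$. Therefore $\mathcal I_\Psi(\varphi)=\infty$ for each of the functions $\Psi(t)=e^{ct}$. The boundary values of mappings with exponentially integrable distortion, studied in \cite{CCH,KN,Zak}, thus require a condition of a different form.
\end{remark}

\end{document}
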